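\documentclass{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\setlist{topsep=3pt,itemsep=1pt}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\good}{\mathsf{good}}
\newcommand{\forced}{\mathsf{forced}}
\newcommand{\patient}{\mathsf{patient}}
\newcommand{\eager}{\mathsf{eager}}

\title{Online Service with Delay on a Line:\\ A Constant Competitive Ratio for One Vehicle and $\Theta(k)$ for $k$ Vehicles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to route vehicles online when the waiting of every customer counts. In the online service with delay problem, $k$ vehicles serve requests that arrive over time in an $n$-point metric, and the objective is the distance traveled plus the total waiting cost. Weighted flow time and hard deadlines are special cases of the waiting cost. Whether a constant competitive ratio is possible has been open even for one vehicle on a line. There the best known ratio is $O(\log n)$, which is tight for a class of algorithms containing the best known ones.

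Our main result is a deterministic $O(k)$-competitive algorithm for all line metrics. This is a constant ratio for one vehicle, and for every $k<n$ it is optimal among deterministic algorithms up to a constant factor. The core of the proof is an $O(1)$-competitive algorithm for delivery from a depot that an adversary moves. We combine it with a rule that steers $k$ imaginary depots. The algorithm uses the waiting costs of a request from the moment it arrives. We show that this is necessary: if deadlines are hidden, every algorithm on a line has competitive ratio $\Omega(\log n/\log\log n)$.
\end{abstract}

\section{Introduction}
A delivery service saves distance by serving many customers in one trip, and its customers pay for the saving by waiting. Guo, Li, Luo and Zhang \cite{GLLZ} studied this tension in the online food delivery problem, where vehicles make trips from a depot and the longest wait is minimized. They obtained a constant competitive ratio for uncapacitated vehicles on trees. They also pointed out that, in scheduling, the sum of the flow times is a much harder objective than the maximum. For a vehicle of bounded speed, the sum admits no bounded competitive ratio at all \cite{Blum}.

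The standard model for total waiting in online routing therefore charges for travel instead of timing it. This is the \emph{Online Service with Delay} (OSD) problem of Azar, Ganesh, Ge and Panigrahi \cite{AGGP}. There are $k$ vehicles in a metric on a set $V$ of $n$ points. A request $\rho$ arrives at time $r_\rho$ at a point $v_\rho$, and announces the cost $D_\rho(t)$ of being served at time $t$. It is served when a vehicle visits $v_\rho$. Vehicles move instantaneously and need not return to a depot. The goal is to minimize the total distance plus the total waiting cost. The choice $D_\rho(t)=w_\rho(t-r_\rho)$ gives weighted flow time, and a jump from $0$ to $\infty$ gives a deadline.

For one vehicle, the ratio $O(\log^4 n)$ of \cite{AGGP} was improved to $O(\log^2 n)$ by Azar and Touitou \cite{AT}, and to a deterministic $O(\log n)$ by Touitou \cite{Tou23}. Nothing better was known for a line, the metric of a road, an aisle or a disk head. Bienkowski, Kraska and Schmidt \cite{BKS} had obtained $O(\log n)$ for $n$ equally spaced points. Disser and Thelen \cite{DT} proved an $\Omega(\log n)$ lower bound on this same metric for a class of algorithms that includes those of \cite{BKS,Tou23}. They name the existence of a constant ratio as the main open question on OSD.

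A second motivation is the $k$-server problem, which is OSD with immediate deadlines. Its deterministic ratio on a line is exactly $k$ \cite{MMS,CKPV}. Once requests may wait, the known bounds are randomized and depend on the size of the metric: $O(k\,\mathrm{polylog}\,n)$ for general waiting costs \cite{AGGP}, and polylogarithmic in $n$ and the aspect ratio for deadlines \cite{GKP21}. One would like to know whether waiting really makes the problem harder.

\subsection{Our Results}
We show that on a line it does so by at most a constant factor, for deterministic algorithms. Precise definitions are in Section~\ref{sec:prelim}.

\begin{theorem}[Main Result]\label{thm:main}
There is a deterministic $O(k)$-competitive algorithm for OSD with $k$ vehicles on line metrics. In particular, single-vehicle OSD on a line has a constant competitive ratio.
\end{theorem}

The hidden constant is absolute. It is large, and we make no attempt to optimize it. No deterministic algorithm has ratio below $k$ when $n>k$, even for immediate deadlines \cite{MMS}. So the deterministic competitive ratio is $\Theta(k)$.

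The main step concerns a variant of food delivery in which the depot moves. A single vehicle rides with the depot, whose motion is part of the online input, and leaves it only for round trips. Each request has a deadline and a penalty for missing it. The cost is all the distance covered by the vehicle, plus the penalties.

\begin{theorem}\label{thm:depot}
There is a deterministic $O(1)$-competitive algorithm for delivery from a moving depot on a line.
\end{theorem}

As in \cite{AGGP,AT,Tou23}, our algorithm is \emph{clairvoyant}: it learns $D_\rho$ when $\rho$ arrives. For flow time this is no assumption. For general waiting costs it cannot be removed.

\begin{theorem}\label{thm:LB}
Suppose that a deadline is revealed only when it is reached. Then every randomized algorithm for single-vehicle OSD with deadlines on $n$ equally spaced points has competitive ratio $\Omega(\log n/\log\log n)$.
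\end{theorem}

Our results are specific to lines. They do not settle OSD on trees, nor total flow time in the speed-augmentation model of \cite{GLLZ}.

\subsection{An Overview of Techniques}
Suppose the depot drifts away from a pending request. If we wait for the deadline, the trip may be far longer than the one the optimum made earlier. If we go early, further requests may arrive in the same place, and the optimum may serve them all with one later trip.

Call a point between the request and the depot \emph{credited} if the input proves that the optimum has to cross it. Waiting is affordable while a constant fraction of the way is credited. This suggests making the trip when the fraction falls to a threshold, and charging it to the uncredited points. That rule alone fails. A trip leaves behind an interval whose fraction is exactly the threshold. An older request followed by many such intervals reaches the threshold too, and the same points are charged at logarithmically many scales.

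We break this recursion by letting a request look at the older requests behind it. If the way to one of them is nearly used up, the new request becomes \emph{eager}, and is served as soon as its distance doubles. An eager trip leaves a well-credited interval, which protects the older request. Requests that may wait for the threshold are \emph{patient}. Eager trips could also nest deeply, so a request never looks past an eager one. Then the eager trips inside another eager trip are sparse, since each needs a much longer used-up interval next to it. Each kind of trip thus keeps the other kind affordable.

For Theorem~\ref{thm:main}, we give every vehicle an imaginary depot. At the deadline of a request, the two adjacent depots move towards it, as in the double coverage algorithm \cite{CKPV}. The optimum may have left long before. We therefore limit the move by the length of the road that no other request has used as evidence in the meantime. As in \cite{GLLZ}, all comparisons with the optimum count how often each piece of road is crossed.

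\subsection{Other Related Works}
\noindent{\bfseries Multi-Level Aggregation}\ \ Delivery from a fixed depot on a tree, with travel plus waiting as the objective, is the multi-level aggregation problem. On a path, constant ratios follow by going a constant factor farther than necessary \cite{BKV,BBB}, and our trips do the same. On trees of depth $D$, Ahmadian et al.\ \cite{ACK} give an $O(D)$ ratio. The idea of letting waiting costs pay for pieces of road also appears in \cite{BKV,AGGP}.\medskip

\noindent{\bfseries Variants of Service with Delay}\ \ Ratios linear in $k$ are known on uniform metrics \cite{AGGP,KMWW}. Gupta, Kumar and Panigrahi \cite{GKP22} study caching with delay through time windows with penalties, a device we use as well. Lu et al.\ \cite{LRLT} obtain constant ratios for a different objective, in which each batch pays only its longest wait. Without clairvoyance, the ratio on general metrics is $\sqrt n$ up to logarithmic factors \cite{AGGP,Tou25}.

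\subsection{Organization}
Section~\ref{sec:prelim} defines the problem and replaces waiting costs by penalties. Section~\ref{sec:single} treats one vehicle with a moving depot and proves Theorem~\ref{thm:depot}. Section~\ref{sec:multi} steers $k$ depots and proves Theorem~\ref{thm:main}. The reduction to penalties is in Appendix~\ref{app:tickets}, and Theorem~\ref{thm:LB} is proved in Appendix~\ref{app:LB}.

\section{Preliminary}\label{sec:prelim}
An instance of OSD on a line has a set $V\subseteq\bbR$ of $n\ge2$ points, and $k$ vehicles that start at a point $o\in V$. These are known upfront. Finitely many requests $\rho=(r_\rho,v_\rho,D_\rho)$ arrive online. The function $D_\rho:[r_\rho,\infty)\to[0,\infty]$ is non-decreasing and left-continuous, has $D_\rho(r_\rho)=0$, and tends to infinity. At any time a vehicle may traverse any finite walk, paying its length. If $t\ge r_\rho$ is the first time at which a vehicle visits $v_\rho$, then $\rho$ costs $D_\rho(t)$. An algorithm is $\beta$-competitive if its cost is always at most $\beta$ times the offline optimum.\medskip

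\noindent{\bf Tickets}\ \ We work with the following form of the problem, in which vehicles may move anywhere on $\bbR$. Time is a finite sequence of \emph{steps}. A \emph{ticket} $q$ has a location $x_q$, a penalty $\pi_q\in(0,\infty]$, and a \emph{window} $[r_q,d_q]$ of steps. It is released at the beginning of step $r_q$, and its deadline is at the end of step $d_q$. Each step contains at most one release or deadline. A ticket is \emph{met} if a vehicle visits $x_q$ during its window, and \emph{missed} otherwise. The cost is the distance traveled plus the penalties of the missed tickets. An online algorithm knows the relative order of the deadlines of the released tickets, and it is told at the beginning of a step whether the step ends with a deadline.

\begin{lemma}\label{lem:tickets}
A deterministic $\beta$-competitive algorithm for tickets yields a deterministic $(2\beta+1)$-competitive algorithm for OSD on a line, with the same number of vehicles.
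\end{lemma}

\noindent{\bf Conventions}\ \ All subsets of $\bbR$ below are finite unions of intervals. We write $|S|$ for the length of $S$, and ignore finite sets of points. Each elementary operation of our algorithms creates $O(1)$ new interval endpoints, so they use polynomially many arithmetic operations in $k$ and the number of tickets.

\section{Online Single-Vehicle Delivery from a Moving Depot}\label{sec:single}
In this section we prove Theorem~\ref{thm:depot}. Let $b$ denote the current position of the depot. In each step the depot may move continuously in one direction, and $T$ is the total distance it moves. The vehicle moves with it, and can make a round trip at any moment. We assume that every ticket is released strictly to the left of the depot. Tickets released to its right are handled by a mirrored copy of the algorithm, and tickets released at the depot are met at once.

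For use in Section~\ref{sec:multi}, we compete against a relaxation of the optimum. A \emph{marking} consists of a set $M_t\subseteq\bbR$ for each step $t$. It \emph{covers} a ticket $q$ if every point that lies in $(x_q,b]$ throughout the window of $q$ belongs to $M_t$ for some $t\in[r_q,d_q]$. Its \emph{value} is
\[
\sum_t|M_t|+\sum_{q\text{ not covered}}\pi_q .
\]

\begin{theorem}\label{thm:marking}
There is a deterministic online algorithm whose cost is $O(T+\mu)$, where $\mu$ is the value of any marking.
\end{theorem}

This implies Theorem~\ref{thm:depot}. Given an offline solution, let $M_t$ be the set of points traversed by its round trips in step $t$. Every ticket that it meets is covered, so both $\mu$ and $T$ are at most its cost.

\subsection{Description of the Algorithm}
\noindent{\bf The Road}\ \ The \emph{road} is the current interval $(-\infty,b]$. A point $e$ of the road may have a \emph{holder}, which is a ticket. Let $h(e)$ be the deadline of the holder, with $h(e)=\infty$ if there is none. A ticket may keep holding points after it is met and after its deadline. A point may also carry a \emph{patient coin} and an \emph{eager coin}. Amounts of coins are measured by length. Initially there are no holders and no coins.

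To \emph{refresh} a point is to drop its holder and give it both coins. A point is refreshed when it joins the road, as the depot moves right. A point that leaves the road loses its holder and its coins. We say that a point is \emph{disturbed} when it is refreshed or leaves the road. The algorithm itself refreshes only intervals of the form $(x,b]$. Hence:
\begin{equation}\label{eq:suffix}
\text{if $e$ stays on the road undisturbed during some period, then so does every $e'<e$.}
\end{equation}

\noindent{\bf Accepting Tickets}\ \ Write $I_q=(x_q,b]$ and $L_q=b-x_q$. Algorithm~\ref{alg:accept} decides which tickets we commit to meeting. Refunds go only to tickets with later deadlines, so each ticket has at most one turn in a run. A run never increases $h$ at any point.

\begin{algorithm}[h]
\caption{Upon the Release of a Ticket}\label{alg:accept}
\begin{algorithmic}[1]
\State give the new ticket a budget equal to its penalty
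\While{some ticket that is not accepted has a positive budget}
\State let $q$ be such a ticket with the earliest deadline
\State $q$ becomes the holder of the points $e\in I_q$ with $h(e)>d_q$, in order of decreasing $h(e)$ (ties from left to right), and pays their length from its budget, until the points or the budget run out
\State refund to each former holder the length it lost
\If{$h(e)\le d_q$ for all $e\in I_q$}
\State \emph{accept} $q$
\State make $q$ \emph{active}, unless some active $p$ has $x_p\le x_q$ and $d_p<d_q$ \label{step:activate}
\EndIf
\EndWhile
\end{algorithmic}
\end{algorithm}

\noindent{\bf Active Tickets}\ \ An active ticket starts out \emph{patient} and may later turn \emph{eager}, which is permanent. For an active $q$, let $s_q$ be the minimum of $L_q$ since its activation. Its \emph{credit} is
\[
C_q=\{e\in I_q: h(e)\le d_q\}.
\]
We have $C_q=I_q$ at activation, and a point stays in $C_q$ until it is disturbed. A point of $I_q$ is \emph{good for $q$} if it is in $C_q$ or carries a patient coin. Let $\good_q(y)$ be the length of the set of points in $(x_q,y]$ that are good for $q$.

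A \emph{witness} for a patient ticket $q$ is an active ticket $p$ with $x_p<x_q$, such that no eager active ticket is located in $[x_p,x_q]$ and
\begin{equation}\label{eq:witness}
\good_p(x_q)+s_q\le\frac{x_q-x_p}{16}.
\end{equation}

In a \emph{trip for $q$}, the vehicle goes a distance $40L_q$ to the left and returns. We call $L_q$ the \emph{size} of the trip and $I_q$ its \emph{interval}. The trip deactivates every active $p$ with $L_p\le40L_q$. Any other active $p$ \emph{survives} the trip, and satisfies
\begin{equation}\label{eq:survive}
x_q-x_p>39L_q .
\end{equation}

After each run of Algorithm~\ref{alg:accept}, at every moment of the motion of the depot, and at the end of each step, we repeatedly apply the first of the following rules that applies to some active ticket $q$.
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item If $L_q=0$, deactivate $q$.
\item If $q$ is patient and has a witness, $q$ turns eager.
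\item If $q$ is eager and $L_q\ge2s_q$, make an \emph{eager trip} for $q$, and remove the eager coins from $I_q$.
\item If $q$ is patient and $|C_q|\le L_q/64$, make a \emph{patient trip} for $q$, and remove the patient coins from $I_q$.
\item If it is the end of step $d_q$, make a \emph{forced trip} for $q$, and refresh $I_q$.
\end{enumerate}
The conditions are closed and piecewise linear in $b$, and each ticket is subject to at most two applications. So the process is well defined.

Let $\forced$, $\patient$ and $\eager$ be the total sizes of the trips of the three kinds. The total amount of coins of either kind that is ever created is at most $T+\forced$.

\subsection{Basic Properties}
\begin{lemma}\label{lem:fresh}
If $q$ holds $e$, then $e$ has been on the road and undisturbed since the release of $q$.
\end{lemma}
\begin{proof}
A disturbance drops the holder, so it suffices to consider the moment at which $q$ takes $e$. We use induction on time. The claim is clear at the release of $q$. At any later turn, $q$ has lost some point $e_0$ to a ticket $q'$ in the same run. Since $q'$ takes points in order of decreasing $h$, all points of $I_{q'}$ have had $h\le d_q$ since then. Thus $e\le x_{q'}<e_0$. The claim held for $e_0$, and follows for $e$ by \eqref{eq:suffix}.
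\end{proof}

Define the \emph{core} of an active ticket $q$ as $K_q=(x_q,\,x_q+\frac34s_q]$.

\begin{lemma}\label{lem:core}
If $p$ and $q$ are active and $x_p\le x_q$, then $K_q\subseteq C_p$. This includes the case $p=q$.
\end{lemma}
\begin{proof}
Since the activation of $q$, the depot has not been to the left of $x_q+s_q$. A forced trip that $q$ survives refreshes only the rightmost fortieth of $I_q$, or less. So $K_q$ has been undisturbed since the activation of $q$.

If $p$ was activated no later than $q$, then $d_q\le d_p$ by line~\ref{step:activate}, and $h\le d_q$ held on $K_q$ when $q$ was activated. Otherwise, $h\le d_p$ held on $K_q\subseteq I_p$ when $p$ was activated. In both cases $h$ has not increased on $K_q$ since then.
\end{proof}

\begin{lemma}\label{lem:turn}
A ticket $q$ turns eager only at a moment when $L_q=s_q$. Consequently, an eager ticket always has $L_q\le2s_q$, with equality at an eager trip for it.
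\end{lemma}
\begin{proof}
Suppose that $q$ is patient and has no witness, and consider how it could get one. Algorithm~\ref{alg:accept} does not decrease $\good_p(x_q)$ for any active $p$, and a newly activated $p$ with $x_p<x_q$ has $\good_p(x_q)=x_q-x_p$. Tickets that turn eager create no witnesses. As long as $q$ stays active, trips and the motion of the depot affect no point and no ticket at or to the left of $x_q$. The only remaining possibility is a decrease of $s_q$. So $q$ turns eager either in the step of its activation, before the depot moves, or while $s_q$ decreases. In both cases $L_q=s_q$. The second statement follows from (R3) and continuity.
\end{proof}

\subsection{Upper Bound on Forced Trips and Penalties}
Fix a marking, and let $\mu$ be its value.

\begin{lemma}\label{lem:forced}
We have $\forced\le64\mu$. The total penalty of the missed tickets is at most $T+\forced+\mu$.
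\end{lemma}
\begin{proof}
At a forced trip for $q$, say that every point of $C_q$ has a \emph{tick}. Every point that has a holder at the end of the input also has a tick. Let $Z$ be the integral, over all points $e$, of the number of ticks of $e$. We first show that $Z\le\mu$.

Consider a tick of $e$ with holder $p$. The deadline of $p$ has been reached, and by Lemma~\ref{lem:fresh} the point $e$ lay in $(x_p,b]$ throughout the window of $p$. So if $p$ is covered, then $e\in M_t$ for some $t\in[r_p,d_p]$. A forced trip refreshes the points that tick, so by Lemma~\ref{lem:fresh} the holders at different ticks of $e$ have disjoint windows. Hence the ticks with covered holders contribute at most $\sum_t|M_t|$ to $Z$. Next, a ticket $p$ gets no refund when it is dropped from a point. So the ticks with holder $p$ contribute at most $\pi_p$. Summing over the uncovered tickets gives $Z\le\mu$.

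At a forced trip for $q$ we have $|C_q|\ge L_q/64$. For a patient $q$ this holds since (R4) does not apply. For an eager $q$, Lemmas~\ref{lem:core} and~\ref{lem:turn} give $|C_q|\ge\frac34s_q\ge\frac38L_q$. Thus $\forced\le64Z\le64\mu$.

An active ticket is deactivated by its deadline, and only when the vehicle reaches it. If an accepted ticket $q$ is not activated because of $p$, then the vehicle passes $x_q$ in time on its way to $x_p$. So a missed ticket was never accepted, and its final budget is zero. Its penalty equals the length from which it was dropped plus the length it holds at the end. Over all tickets, these two quantities sum to at most $T+\forced$ and $Z$, respectively.
\end{proof}

\subsection{Upper Bound on Patient Trips}
The purpose of eager tickets is to maintain the following invariant.

\begin{lemma}\label{lem:prefix}
If $p$ is active and patient, then $\good_p(y)\ge(y-x_p)/32$ for every $y\in[x_p,b]$.
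\end{lemma}
\begin{proof}
All of $I_p$ is good when $p$ is activated, and refreshed points are good. So the invariant can only be broken by a patient trip, for a ticket $q$, that $p$ survives. Such a trip does not change $C_p$, nor $\good_p(y)$ for $y\le x_q$. Let $y\in(x_q,b]$, and consider the state just before the trip.

Suppose that no eager ticket is located in $[x_p,x_q]$, and let $G=x_q-x_p$. Rule (R2) does not apply, so \eqref{eq:witness} fails. Also $s_q\le L_q<G/39$ by \eqref{eq:survive}. Therefore, after the trip,
\[
\good_p(y)\ge\good_p(x_q)>\frac G{16}-L_q\ge\frac{G+L_q}{32}\ge\frac{y-x_p}{32}.
\]

Now suppose that an eager ticket $g$ is located in $[x_p,x_q]$. Lemma~\ref{lem:turn} gives $y-x_g\le2s_g$, so $K_g$ contains at least $3/8$ of $(x_g,y]$. By Lemma~\ref{lem:core}, $K_g\subseteq C_p$. Therefore, after the trip,
\[
\good_p(y)\ge\good_p(x_g)+\frac38(y-x_g)\ge\frac{y-x_p}{32}.\qedhere
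\]
\end{proof}

At a patient trip for $q$, the good points of $I_q$ have length at least $L_q/32$, and $|C_q|\le L_q/64$. So the trip removes at least $L_q/64$ patient coins. It follows that
\begin{equation}\label{eq:patient}
\patient\le64\,(T+\forced).
\end{equation}

\subsection{Upper Bound on Eager Trips}
\begin{lemma}\label{lem:eager}
An eager trip for a ticket $g$ removes at least $L_g/4$ eager coins.
\end{lemma}
\begin{proof}
Consider the state just before the trip. Let $s=s_g$ and $z=x_g+s$, so that $b=z+s$. Let $\tau$ be the moment at which the depot last left $z$. By Lemma~\ref{lem:turn}, $g$ has been eager ever since $\tau$. We show that at least half of $(z,b]$ carries eager coins.

For each earlier eager trip made after $\tau$, define its \emph{remnant} as the set of points of its interval that have since been neither disturbed nor included in the interval of another eager trip. The remnants are pairwise disjoint. By \eqref{eq:suffix}, each is a prefix of the interval of its trip. Every point of $(z,b]$ was refreshed after $\tau$, so it either carries an eager coin or lies in a remnant.

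The ticket $g$ survived all these trips, so each has size less than $2s/40$. Hence the remnants whose left endpoint is at most $z$ occupy a length of at most $s/20$ in $(z,b]$. Let the other non-empty remnants be $W_j=(x_j,y_j]$ for $j=1,\dots,m$, where $z<x_1<\dots<x_m$. Let $W$ be their union, and let $g_j$ be the ticket for which the trip of $W_j$ was made. Since $x_j>z$, the ticket $g_j$ was activated after $\tau$.

For $i<j$, the trip for $g_i$ took place before $g_j$ was activated. Indeed, it preceded the trip for $g_j$, since otherwise $W_j$ would be empty. And if $g_j$ had been active at that time, it would have been deactivated without a trip of its own.

Fix $j$, and let $p=p_j$ be the witness with which $g_j$ turned eager. Since $g$ was eager at that moment, $x_p>x_g$. We claim that at that moment, for each $i<j$, at least $3/8$ of $W_i\cap(x_p,x_j]$ was in $C_p$. Recall that $W_i$ has been undisturbed since the trip for $g_i$.
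\begin{itemize}
\item If $p$ was activated after this trip, then all of $W_i\cap(x_p,x_j]$ entered $C_p$ at the activation.
\item Otherwise $p$ survived this trip, so $x_p<x_i$. At the trip, the core of $g_i$ was contained in $C_p$ by Lemma~\ref{lem:core}. The core was the first $3/8$ of the interval of the trip, so it contains at least $3/8$ of the prefix $W_i$.
\end{itemize}
Moreover, $|W_j|$ is at most twice the value of $s_{g_j}$ at that moment, since $s_{g_j}$ never increases. With $\good_p$ and $s_{g_j}$ evaluated at that moment, \eqref{eq:witness} gives
\begin{equation}\label{eq:sparse}
\big|W\cap(x_{p_j},y_j]\big|\le\frac83\,\good_{p_j}(x_j)+2s_{g_j}\le\frac{x_j-x_{p_j}}6 .
\end{equation}

We now select indices greedily. Start with $m$. After selecting $j$, select the largest $j'$ with $x_{j'}<x_{p_j}$, if there is one. For the selected indices, the intervals $(x_{p_j},y_j]$ cover $W$, and the intervals $(x_{p_j},x_j]$ are disjoint subsets of $I_g$. Summing \eqref{eq:sparse} over them gives $|W|\le2s/6$. So the amount of eager coins in $(z,b]$ is at least $s-s/20-s/3\ge s/2=L_g/4$.
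\end{proof}

By Lemma~\ref{lem:eager}, $\eager\le4(T+\forced)$. The vehicle travels $T+80(\forced+\patient+\eager)$. By \eqref{eq:patient} and Lemma~\ref{lem:forced}, both this distance and the penalties are $O(T+\mu)$. This proves Theorem~\ref{thm:marking}.

\section{Online Multiple-Vehicle Service on a Line}\label{sec:multi}
We now consider the ticket problem with $k$ free vehicles, and write $\opt$ for its optimum. We move $k$ imaginary depots so that their motion is short and the resulting moving-depot instances have cheap markings.

\subsection{Moving the Depots}
The depots have positions $b_1\le\dots\le b_k$, all initially equal to $o$. Put $b_0=-\infty$ and $b_{k+1}=\infty$. The intervals $(b_i,b_{i+1})$ are the \emph{gaps}. The \emph{neighbors} of a point in this gap are those of $i$ and $i+1$ that belong to $\{1,\dots,k\}$. The depots move only in deadline steps, according to Algorithm~\ref{alg:depots}. We run it for every ticket, even one that has already been met.

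\begin{algorithm}[h]
\caption{In Step $d_q$, if $x_q$ Is Not the Position of a Depot}\label{alg:depots}
\begin{algorithmic}[1]
\For{each neighbor $i$ of $x_q$}
\State $U_i\gets$ the set of points between $b_i$ and $x_q$ that have not been \emph{stamped} since step $r_q$
\EndFor
\State $f_q\gets$ the minimum of $\pi_q$ and of the lengths $|U_i|$
\For{each neighbor $i$ of $x_q$}
\State stamp the leftmost subset $S_i\subseteq U_i$ of length $f_q$, and move $b_i$ by $f_q$ towards $x_q$
\EndFor
\end{algorithmic}
\end{algorithm}

No depot passes $x_q$, so the depots stay in order. In each step, the length stamped equals the total distance moved.

Vehicle $i$ rides with depot $i$. A ticket released at the position of a depot is met at once. Any other ticket is assigned, at its release and permanently, to its nearest neighbor, with ties broken arbitrarily. Depot $i$ thus has a \emph{left instance} and a \emph{right instance}, consisting of its tickets that were released on the respective side. We run the algorithm of Theorem~\ref{thm:marking}, or its mirror image, on each of these $2k$ instances. Trips are instantaneous, so vehicle $i$ can make the trips of both its instances.

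\subsection{Upper Bound on the Motion of the Depots}
Let $\Phi$ be the total distance moved by the depots. The next proof uses the two potential functions from the analysis of double coverage \cite{CKPV}. The stamps account for the optimum serving a ticket before we react to it.

\begin{lemma}\label{lem:motion}
$\Phi\le3k\cdot\opt$.
\end{lemma}
\begin{proof}
Call a run of Algorithm~\ref{alg:depots} \emph{outer} if $x_q$ has one neighbor, and \emph{inner} otherwise. Let $X$ be the distance moved in outer runs. The quantity $\sum_{i<j}(b_j-b_i)$ starts at $0$ and is non-negative. An outer run increases it by $(k-1)f_q$. An inner run decreases it by $2f_q$, which is the distance moved in that run. Hence $\Phi\le kX$, and it remains to prove $X\le3\,\opt$.

Fix an offline solution with distance $A$ and penalty $P$, and let $y_1\le\dots\le y_k$ be the sorted positions of its vehicles. In total the $y_i$ move at most $A$. In each step, let the offline solution move before the depots. The potential $\Psi=\sum_i|b_i-y_i|$ starts at $0$, and the offline moves increase it by at most $A$. For a run on $q$, let $\chi_q$ be the length of the set of points that are stamped in the run and are crossed by an offline vehicle during the window of $q$. Tickets that stamp the same point have disjoint windows, so $\sum_q\chi_q\le A$.

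Suppose that the offline solution meets $q$, at a moment when $y_j=x_q$. Let $x_q\in(b_i,b_{i+1})$ at the start of the run. Assume $j\le i$; the case $j\ge i+1$ is symmetric, with depot $i+1$ in place of depot $i$. Then $y_i\ge x_q$ at that moment. So every point of $S_i$ to the right of the present $y_i$ has been crossed during the window. The move of depot $i$ changes $\Psi$ by
\[
-f_q+2\,\big|(b_i,b_i+f_q]\cap(y_i,\infty)\big|\ \le\ -f_q+2\,\big|S_i\cap(y_i,\infty)\big|\ \le\ -f_q+2\chi_q .
\]
The first inequality holds because $S_i$ has length $f_q$ and lies to the right of $b_i$. The other neighbor, if there is one, adds at most $f_q$. So $\Psi$ changes by at most $2\chi_q$ in an inner run, and by at most $2\chi_q-f_q$ in an outer run.

If the offline solution misses $q$, then the same two bounds hold with $\pi_q$ in place of $\chi_q$, because $f_q\le\pi_q$. Summing all changes gives $0\le A+2A+2P-X$. Hence $X\le3(A+P)$.
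\end{proof}

\subsection{Constructing the Markings}
\begin{lemma}\label{lem:markings}
The $2k$ instances have markings of total value at most $27\Phi$.
\end{lemma}
\begin{proof}
We construct the marking for the left instance of depot $i$; right instances are symmetric. In this proof, ``the gap'' is the moving interval $(b_{i-1},b_i)$. First, whenever Algorithm~\ref{alg:depots} runs in step $t$ on a ticket located in the gap, we put the stamped points in $M_t$.

If $i>1$, we also divide the steps into \emph{stages}. Let $G$ be the length of the gap when a stage begins. The stage ends with the first step by whose end depots $i-1$ and $i$ have together moved at least $G/5$ during the stage. In that step we mark all points that were in the gap at some moment of the stage. We call this a \emph{sweep}. Its length is at most $6$ times the distance the two depots moved in the stage. An unfinished last stage has no sweep.

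We claim that every ticket $q$ of the instance is covered or has $f_q=\pi_q$. If depot $i$ reaches $x_q$ during the window, then $q$ is trivially covered. If the stage containing step $r_q$ ends by step $d_q$, then its sweep covers $q$. Assume that neither happens.

Suppose $i>1$. From the beginning of the stage through step $d_q$, the two depots move less than $G/5$. So the gap is longer than $4G/5$ at the release of $q$. Since depot $i$ is the nearer neighbor, the interval $J=(b_{i-1},x_q)$ at that moment is longer than $2G/5$. During the window, depot $i-1$ passes over less than $G/5$ of $J$. In particular, $x_q$ stays in the gap. The rest of $J$ can be stamped only by runs in the gap. These stamp less than $G/5$ in total, including the run on $q$. So the run on $q$ does not use up $U_{i-1}$, that is, $f_q<|U_{i-1}|$.

Thus, both for $i>1$ and for $i=1$, the point $x_q$ stays in the gap and $f_q=\min\{\pi_q,|U_i|\}$. Suppose $f_q=|U_i|$. Then every point that lies in $(x_q,b_i]$ throughout the window is stamped in the window, at the latest by $q$ itself. The point is in the gap when it is stamped, so it is marked. Hence $q$ is covered, which proves the claim.

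By the claim, the uncovered tickets of all instances have total penalty at most $\sum_qf_q\le\Phi$. Each gap belongs to at most two instances, so the stamps contribute at most $2\Phi$. Each depot bounds two gaps, so the sweeps contribute at most $4\cdot6\Phi$. The total is at most $27\Phi$.
\end{proof}

The motion of each depot appears in two instances. By Theorem~\ref{thm:marking} and Lemma~\ref{lem:markings}, our total cost is $O(2\Phi+27\Phi)$, which is $O(k)\cdot\opt$ by Lemma~\ref{lem:motion}. Together with Lemma~\ref{lem:tickets}, this proves Theorem~\ref{thm:main}.

\appendix
\section{From Waiting Costs to Tickets: Proof of Lemma~\ref{lem:tickets}}\label{app:tickets}
Let $\delta$ and $\Delta$ be the smallest and largest distances between distinct points of $V$. We do nothing until the first request outside $o$ arrives, since earlier requests are served at once. So we may assume that the optimum is at least $\delta$.

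When the $j$-th request $\rho$ arrives, choose integers $i_0<i_1$ with $2^{i_0}\le2^{-j}\delta$ and $2^{i_1}\ge2\Delta$. For each integer $i\in[i_0,i_1]$, release a ticket at $v_\rho$ with deadline $\max\{t:D_\rho(t)\le2^i\}$. The maximum exists since $D_\rho$ is left-continuous and tends to infinity. The penalty is $2^i$ for $i<i_1$, and $\infty$ for $i=i_1$. Each release and each deadline gets its own step, in order of time. Among simultaneous events, releases come first, and remaining ties are broken by order of creation.

We simulate the ticket algorithm. Whenever a simulated vehicle visits a pending request, we move the corresponding real vehicle there. By the triangle inequality, the real distance is at most the simulated one. Let $i$ be the smallest index of a ticket of $\rho$ that is met; it exists since the last penalty is infinite. Then the waiting cost of $\rho$ is at most $2^i=2^{i_0}+\sum_{i_0\le i'<i}2^{i'}$, and the sum consists of penalties of missed tickets. So our cost exceeds that of the ticket algorithm by at most $\sum_j2^{-j}\delta\le\delta$.

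It remains to show that the ticket optimum is at most twice the OSD optimum. Take an OSD solution. Perform its moves at time $t$ in the first deadline step whose time is at least $t$, and omit them if there is no such step. If $\rho$ had waiting cost $D$, then all its tickets with $2^i\ge D$ are met. If $D\le2^{i_1}$, its missed penalties therefore sum to at most $2D$. Otherwise, we add a round trip to $v_\rho$ in the last of its release steps. This meets all its tickets, at a cost of at most $2\Delta<D$. The lemma follows.

\section{Lower Bound without Clairvoyance: Proof of Theorem~\ref{thm:LB}}\label{app:LB}
Let $\lambda\ge2$ be an integer, $s_j=(2\lambda)^j$, $N=s_\lambda$, $V=\{0,1,\dots,N\}$ and $o=0$. Then $\lambda=\Theta(\log n/\log\log n)$; for other values of $n$ we use an initial part of the line. By Yao's principle, it suffices to give a random input that is hard for deterministic algorithms.

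At each time $t\in\{1,\dots,N\}$, a request arrives at point $t$ with an immediate deadline. For each \emph{level} $j\in\{0,\dots,\lambda-1\}$, divide the time interval $(0,N]$ into \emph{blocks} $(a,a+s_{j+1}]$. Each block has $\lambda$ further requests. For $m=0,\dots,\lambda-1$, one arrives at time $a+(m+1)s_j$ at point $a+ms_j$. Independently with probability $1/\lambda$, it is \emph{urgent} and has deadline $a+s_{j+1}$. Otherwise its deadline is $N+1$.

An offline vehicle follows the immediate requests, serves each urgent request by a round trip when it arrives, and returns to $0$ at time $N+1$. The round trips cost $2s_j$ per block in expectation, which is $N/\lambda$ per level. So the expected optimum is at most $3N$.

Now fix a deterministic online algorithm. Let $z_t$ be the largest distance to the left of point $t$ that its vehicle reaches during the time interval $[t,t+1)$. Its cost is at least $\sum_tz_t$. Define $\varphi_j(z)=\min\{z,s_{j+1}\}$ for $z\ge s_j$, and $\varphi_j(z)=0$ otherwise. Since the $s_j$ grow geometrically, $\sum_j\varphi_j(z)\le3z$.

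Consider a block $(a,a+s_{j+1}]$ of level $j$. The level-$j$ requests served during $[t,t+1)$ lie at distinct multiples of $s_j$ in $[t-z_t,\,t-s_j]$, so there are at most $z_t/s_j$ of them. There are two cases.
\begin{itemize}
\item At least $\lambda/2$ requests of the block are served before time $a+s_{j+1}$. Then the sum of $\varphi_j(z_t)$ over the times $t$ of the block is at least $\lambda s_j/2=s_{j+1}/4$.
\item Otherwise, at least $\lambda/2$ of them are still pending, and the algorithm has learned nothing about which are urgent. With conditional probability at least $1-e^{-1/2}>1/3$, one of them is. Then $z_t\ge s_{j+1}/2$ for $t=a+s_{j+1}$.
\end{itemize}
So the expected sum over the block is at least $s_{j+1}/6$. Adding over all blocks and levels gives $3\,\mathbb{E}\sum_tz_t\ge\lambda N/6$. The competitive ratio is therefore at least $\lambda/54$, which proves Theorem~\ref{thm:LB}.

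\end{document}
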